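\documentclass{amsart}

\title[Smooth free transformations of $S^1\times S^3$]{Smooth free transformations of $S^1\times S^3$\\ of arbitrary period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
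\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdry}{\partial}
\newcommand{\longra}{\longrightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{abstract}
Let $d>1$ be any integer.
We prove that a closed smooth $4$-manifold homotopy equivalent to the product of a circle and a lens space of order $d$ has the $\rho$-invariant of a lens space.
For odd $d$, it is therefore topologically $h$-cobordant to such a product.
Hence only finitely many of the infinitely many free actions on $S^1\times S^3$ of a given square-free odd period are smoothable.
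For odd prime period at most $19$, these are exactly the linear actions.

The proof compares instantons of ranks two and three on the infinite cyclic cover.
The main issue is that instantons of fractional charge break apart.
It is handled by stable cohomotopy: if $\rho$ were not linear, then all of them could be removed by a perturbation, and we show that this is impossible.
\end{abstract}

\maketitle

%------------------------------------------------------------------------------
\section{Introduction}

Let $d>1$ be an integer, and write $G:=C_d$.
For faithful characters $\xi$ and $\eta$ of $G$, let $L(\xi,\eta)$ be the lens space covered by the unit sphere of $\xi\oplus\eta$.
Consider a closed oriented topological $4$-manifold $X$ homotopy equivalent to $S^1\times L$ for such a lens space $L$.
Its infinite cyclic cover $Z$ contains a closed hypersurface $Y$ that separates the two ends.
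Some multiple $r\wt Y$ of the $G$-cover of $Y$ bounds a compact free $G$-manifold $P$.
Define
\[
\rho_X(g) ~:=~ \tfrac1r \sign(g,P) \qquad\text{for } 1\neq g\in G.
\]
This is independent of $P$ by the $G$-signature theorem.
It is independent of $Y$ because the universal cover of $X$ has no second homology.
For the product $X=S^1\times L(\xi,\eta)$, one has \cite{AS}
\begin{equation}\label{eqn:linear}
\rho_X ~=~ \pm\frac{(1+\xi)(1+\eta)}{(1-\xi)(1-\eta)}.
\end{equation}
Call these finitely many functions \emph{linear}.

In the topological category, $\rho_X$ takes infinitely many values.
It is the infinite part of the classification of free actions on $S^1\times S^3$ with quotient of this homotopy type, due to B~Jahren and S~Kwasik for period two \cite{JK} and to Q~Khan for square-free odd period \cite{Khan}.
We determine which values occur for smooth manifolds.

\begin{thm}[Rigidity Theorem]\label{thm:main}
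Let $d>1$ be any integer, and let $X$ be a closed smooth $4$-manifold homotopy equivalent to $S^1\times L$, where $\pi_1L=C_d$.
Then $\rho_X$ is linear.
In particular, only finitely many topological $h$-cobordism classes in this homotopy type contain a smooth manifold.
If $d$ is odd, then $X$ is topologically $h$-cobordant to some $S^1\times L(\xi,\eta)$.
\end{thm}

Call an action on $S^1\times S^3$ \emph{smoothable} if it is smooth for some smooth structure.

\begin{cor}\label{cor:main}
Let $\ell>1$ be square-free odd.
Among the infinitely many topological conjugacy classes of free $C_\ell$-actions on $S^1\times S^3$, the number of smoothable ones is at most
\[
1+\sum_{1<d\,|\,\ell}\varphi(d)\,\bigl|\wt K_0(\Z C_d)\bigr|.
\]
If $\ell\leqslant19$ is prime, then a free $C_\ell$-action is smoothable if and only if it is topologically conjugate to a rotation of the factor $S^1$ or to a linear action on the factor $S^3$.
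\end{cor}

\begin{rem}
Let $X$ be any closed smooth $4$-manifold whose universal cover is homotopy equivalent to $S^3$, such as the quotient of $S^1\times S^3$ by a smooth free action of a finite group.
Let $G$ be a finite cyclic subgroup of $\pi_1X$ that fixes the two ends.
Then $G$ is the torsion of a finite-index subgroup whose cover is homotopy equivalent to some $S^1\times L$, as in the proof of \cite[Proposition~2.1]{Khan}.
So the $\rho$-invariant of $X$ is linear on every such $G$.
For the product of a circle and a $3$-manifold, this follows from geometrization, which we do not use.
\end{rem}

\begin{rem}
The theorem stops short of a homeomorphism classification for general $d$.
Nagy--Nicholson--Powell showed that an $h$-cobordism class of $S^1\times L$ can contain several simple homotopy types, for example if $d=23$ \cite[Theorem~D]{NNP}.
We do not decide whether those manifolds are smoothable.
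\end{rem}

The first assertion of Theorem~\ref{thm:main} is the combination of Theorems~\ref{thm:remove} and~\ref{thm:exist} below.
An anti-self-dual connection on $Z$ of finite energy has energy $8\pi^2k/d$ for an integer $k$, its \emph{level}.
Call a connection \emph{fractional} if $0<k<d$.
In Section~\ref{sec:perturb} we define a class of \emph{admissible equations}, which are possibly large perturbations of the anti-self-duality equation in ranks two and three.

\begin{thm}\label{thm:remove}
If $X$ is smooth and $\rho_X$ is not linear, then some admissible equation has no fractional solution.
\end{thm}

\begin{thm}\label{thm:exist}
If $X$ is smooth, then every admissible equation has a fractional solution.
\end{thm}

These are proven in Sections~\ref{sec:remove} and~\ref{sec:collar}.
Both use the fact that a rank-two solution, plus a flat line, is a reducible solution of rank three.
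If the normal index there is positive, then the rank-three moduli space bounds the link of the reducibles, and the rank-two fundamental class vanishes.
Such a flat line always exists unless the level is one and $\rho_X$ is linear.
We remove the solutions one level at a time, so that no gluing theory for broken trajectories is needed.

The analysis on periodic ends goes back to C~Taubes \cite{Taubes}; see also \cite{Taniguchi}.
The use of the link of a reducible is due to S~Donaldson \cite{Don83} and to Fintushel--Stern \cite{FS}, and comparing different ranks by a circle action is familiar from T~Mochizuki's work \cite{Mochizuki}.
Instantons were applied to group actions on $S^4$ in \cite{Furuta, HL, BM}, and those on the cylinder over a lens space were described by D~Austin \cite{Austin}.

%------------------------------------------------------------------------------
\section{Computation of the index}\label{sec:index}

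Until Section~\ref{sec:classify}, assume that $X$ is smooth and Riemannian.
Write $M$ for its universal cover, so $Z=M/G$.
Select a smooth function $\tau:Z\longra\R$ that increases by one under the covering translation.
Write $Z[a,b]$ and $M[a,b]$ for the preimages of an interval.
After adding tubes, we may assume that $Y=\tau^{-1}(0)$ is a regular level and that $\wt Y$ and $M[0,1]$ are connected.
Orient $\wt Y$ as the boundary of $M(-\infty,0]$.
Note that $Z$ is properly homotopy equivalent to $L\times\R$, so the end compactification $\wh M$ of $M$ is homotopy equivalent to $S^4$.

Fix $l\geqslant3$ and a sufficiently small $\delta>0$.
Write $L^2_{l,\delta}$ for the Sobolev space with weight $e^{\delta|\tau|}$.
The following is a variant of \cite[Proposition~5.1]{Taubes} with no hypothesis on the homology of $Y$.

\begin{lem}\label{lem:AHS}
Let $Q$ be a connected oriented Riemannian $4$-manifold with finitely many ends, at least one, each isometric to an end of $M$.
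Then the complex
\[
L^2_{l+1,\delta}(\Lambda^0)\xrightarrow{~d~}L^2_{l,\delta}(\Lambda^1)\xrightarrow{~d^+~}L^2_{l-1,\delta}(\Lambda^+)
\]
is Fredholm, with cohomology $0$, $H^1_c(Q;\R)$, and $H^+(Q;\R)$.
The identifications are equivariant for any finite group of orientation-preserving isometries.
\end{lem}

\begin{proof}
Suppose $df\in L^2_{l,\delta}$ on an end.
By the Poincar\'e inequality on consecutive slabs, $f$ differs from a constant by an element of $L^2_{l+1,\delta}$.
So $d$ is injective with closed range.
If $d^+a=0$, then $da=0$ by Stokes' theorem.
Since the ends are simply connected at infinity, the first cohomology is $H^1_c(Q;\R)$.

The closed manifold $M/\Z\simeq S^1\times S^3$ has no second cohomology with coefficients in any flat unitary line bundle.
By Fourier transform, the Laplacian on self-dual forms of $M$ is invertible on $L^2$, hence for all small weights.
So on $Q$ it is Fredholm for small weights of either sign, with kernel independent of the weight.
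Thus $d^+$ has closed range, and its cokernel is dual to the space $\mathcal H$ of exponentially decaying closed self-dual forms.

If $\alpha$ is closed and compactly supported and $\alpha^+=d^+a$, then $\int\alpha\wedge\alpha=\int(\alpha-da)^2\leqslant0$.
So $H^+(Q;\R)$ injects into the cokernel.
Conversely, since $H_2(M)=0$, a closed $2$-form has a primitive on each distant slab that is bounded by the norm of the form on a somewhat larger slab.
Cutting off these primitives approximates a decaying closed form by compactly supported closed forms.
Hence $\dim\mathcal H\leqslant\dim H^+(Q;\R)$.
\end{proof}

Let $V_-$ and $V_+$ be unitary representations of $G$ of dimension $N$, regarded also as flat bundles on $Z$.
A \emph{framed connection} of \emph{type} $V=(V_-,V_+,k)$ is a unitary connection $A$ on a bundle over $Z$ that is identified with $V_\pm$ near the ends, such that $A$ differs there from the flat connections by an element of $L^2_{l,\delta}$ and
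\[
\frac{d}{8\pi^2}\int_Z\tr(F_A\wedge F_A)=k.
\]
We only consider types that occur, and we also write $V$ for the bundle.
The framing extends the pullback of $V$ over $\wh M$, and the \emph{level} $k$ is its second Chern number, an integer.
Since $c_1(V)\in H^2(Z;\Z)=\Hom(G,U(1))$, we have $\det V_-=\det V_+$.
Two framed bundles with the same limits differ by a compactly supported $K$-theory class with torsion first Chern class.
So their levels differ by a multiple of $d$.

Let $D_V$ be the operator $d_A^*\oplus d_A^+$ on $V$-valued $1$-forms over $M$, in the weighted spaces and with the weighted adjoint.
It is Fredholm by Lemma~\ref{lem:AHS}.
Define
\[
I(V):=\ind D_V-V_--V_+\in R(G)\qquad\text{and}\qquad i(V):=\langle I(V),1\rangle.
\]

\begin{prop}\label{prop:index}
The virtual representation $I(V)$ has dimension $2k-N$.
For $g\neq1$,
\[
I(V)(g)=-\tfrac12\bigl(1+\rho_X(g)\bigr)V_+(g)-\tfrac12\bigl(1-\rho_X(g)\bigr)V_-(g).
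\]
\end{prop}

\begin{proof}
For the trivial line bundle on $M$, the index is one by Lemma~\ref{lem:AHS}.
So $\ind D_V$ has dimension $N+2k$ by the relative index theorem.

Take $P$ connected, and put $Q_+:=P\cup rM[0,\infty)$ and $Q_-:=rM(-\infty,0]\cup-P$.
The group $G$ acts freely on $Q_+$, whose integral homology is finitely generated.
So its chain complex is equivalent to a finite complex of finitely generated projective $\Z G$-modules.
These are rationally free \cite{Swan}, so the Lefschetz number of $g$ is zero.
With real coefficients, we have $H^3(Q_+)\cong H^1_c(Q_+)\cong H^1(Q_+)\oplus\R^{r-1}$.
Hence the characters satisfy $2H^1_c(g)=r+H^2(g)$.
The intersection form of $Q_+$ is nondegenerate, and it has the same $G$-signature as $P$, because $H_2(M)=0$.
By Lemma~\ref{lem:AHS}, the untwisted index on $Q_+$ at $g$ is therefore $\frac r2(1-\rho_X(g))$.
Similarly, on $Q_-$ it is $\frac r2(1+\rho_X(g))$.

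Since $g$ has no fixed point, changing a twisting bundle on a compact set does not change the index at $g$, and the index on the closed manifold $P\cup-P$ at $g$ is zero.
Cut $rM\sqcup(P\cup-P)$ along $r\wt Y$ and reglue to get $Q_+\sqcup Q_-$.
Excision gives
\[
(\ind D_V)(g)=\tfrac12\bigl(1-\rho_X(g)\bigr)V_+(g)+\tfrac12\bigl(1+\rho_X(g)\bigr)V_-(g).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:index}
Let $E$ be a type of rank two and level $k$, and let $V$ be a type of rank $N$.
\begin{enumerate}
\item If $0<k<d$, then $E_-$ and $E_+$ have no common summand.
\item If $k=1$ and $I(E)=0$, then $\rho_X$ is linear.
\item $i(\End V)\equiv N\pmod2$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Since the determinants agree, a common summand would give $E_-\cong E_+$, and then $d\,|\,k$.

(2) Since the determinants agree, there are characters with $E_-=\chi(1+\xi\eta)$ and $E_+=\chi(\xi+\eta)$.
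Applying (1) to each nontrivial subgroup of $G$ shows that $\xi$ and $\eta$ are faithful.
Note $E_-\pm E_+=\chi(1\pm\xi)(1\pm\eta)$.
So $I(E)=0$ is Equation~\eqref{eqn:linear}, by Proposition~\ref{prop:index}.

(3) Write $V_\pm=\sum\chi_a^\pm$ and $W_\pm:=\sum_{a<b}\chi_a^\pm\ol{\chi_b^\pm}$.
Then $\End V_\pm=N+W_\pm+\ol{W_\pm}$, and $\det W_\pm$ equals $(\det V_\pm)^{N-1}$ modulo squares.
After adding $\psi-\ol\psi$ to $W_+$ for a suitable character $\psi$, we have $\det W_-=\det W_+$.
Bundles on a $3$-complex are stably determined by rank and $c_1$, so $W_\pm$ are the limits of a framed virtual bundle $W$.
The virtual bundle $\End V-N-W-\ol W$ has zero limits, so its level is $jd$ for an integer $j$.
By Proposition~\ref{prop:index}, its invariant $i$ is $2j$.
Finally, $i(W)=i(\ol W)$, and the trivial line has $i=-1$.
\end{proof}

%------------------------------------------------------------------------------
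\section{Description of the spaces of connections}\label{sec:spaces}

From now on, connections have rank at most three.
The first lemma shows that anti-self-dual connections of finite energy can be framed, provided that $\delta<\delta_0$.

\begin{lem}\label{lem:decay}
There are $\eps,\delta_0,R_0>0$ with the following property.
Let $A$ be anti-self-dual on $Z[a,\infty)$ with energy $\cE\leqslant\eps$.
Then, over $Z[a+R_0,\infty)$, it is isomorphic to a flat connection $V_+$ plus a form that is $O(\cE^{1/2}e^{-\delta_0(\tau-a)})$, together with its derivatives.
The constants are independent of $A$ and $a$.
The same holds on the other end.
\end{lem}

\begin{proof}
Work on $M$.
Since $M$ is simply connected, there is $R$ such that all loops in $M[j,j+2]$ contract in the interior of $M[j-R,j+R]$.
Write $\cE_j$ for the energy on the latter.
Cover the smaller slab by balls carrying Uhlenbeck's gauges \cite{Uhlenbeck}.
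The connection forms and the derivatives of the transition functions are $O(\cE_j^{1/2})$.
Finitely many loops generate the fundamental group of the nerve.
They bound fixed discs, so their holonomies are $1+O(\cE_j^{1/2})$.
Thus the gauges patch to one gauge on the slab, with connection form $O(\cE_j^{1/2})$.
Consecutive gauges differ by a nearly constant function on their connected overlap.
So they patch to a gauge on the whole end, with the same bounds.

Write $\cE(j)$ for the energy on $M[j,\infty)$.
The Chern--Simons formula now gives
\[
\cE(j+R)\leqslant\cE(j)\leqslant C\bigl(\cE(j-R)-\cE(j+R)\bigr),
\]
which implies exponential decay.
In this gauge, $G$ acts by matrix-valued functions that converge exponentially to a representation $V_+$.
Average the gauge over $G$ and take its unitary part to make it equivariant.
\end{proof}

We decrease $\eps$ so that $\eps<8\pi^2/d$.

Write $\wt\cB(V)$ for the Hilbert manifold of framed connections of type $V$, modulo isomorphisms that differ from the identity by $L^2_{l+1,\delta}$ on the ends; compare \cite[\S7]{Taubes}.
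Changes of framing give smooth actions of the compact connected groups
\[
\wt K(V):=\Aut_G(V_-)\times\Aut_G(V_+)\qquad\text{and}\qquad K(V):=\wt K(V)/U(1).
\]
Write $\cB(V):=\wt\cB(V)/K(V)$.
The $\psi$-isotypic parts of the limits give $\wt K(V)$-equivariant bundles $\bV^\psi_\pm$ over $\wt\cB(V)$.

Call a connection \emph{irreducible} if its pullback to $M$ has irreducible holonomy.
The group $K(V)$ acts freely on these, with quotient a Hilbert manifold $\cB^*(V)$.
The remaining connections have infinite codimension, so $H^*(\cB^*(V))=H^*_{K(V)}(\wt\cB(V))$.
Here and below, homology and cohomology are rational.

By the proof of Lemma~\ref{lem:AHS}, a decaying closed $2$-form on $M$ has zero self-intersection.
So a connection of nonzero level is not abelian on $M$.
If it is reducible, then it is uniquely a sum $A_0\oplus A_1$, where $A_0$ is irreducible of rank two and $A_1$ has rank one.
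If $A_1$ is anti-self-dual, then it is flat.

\begin{lem}\label{lem:cohomology}
Let $V$ be a type of rank two or three.
\begin{enumerate}
\item $\wt\cB(V)$ is connected, and the determinant line of the linearized anti-self-duality equation over it is orientable.
\item $\cB^*(V)$ has no cohomology in odd degrees.
\item Let $V=E\oplus\chi$, where $E$ has rank two and nonzero level and $\chi$ is a flat line.
Then the map $A\longmapsto A\oplus\chi$ induces a surjection
\[
H^*_{K(V)}(\wt\cB(V))\longra H^*_{\wt K(E)}(\wt\cB(E))=H^*(\cB^*(E))[h],\qquad h:=\tfrac12c_1(\bE_+).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The framed connections with given limits have the weak homotopy type of the space of paths in $\mathrm{Map}(L,BU(N))$ from $V_-$ to $V_+$.
This is equivalent to the gauge group of $V_-$ over $L$.
Since $H^1(L;\Z)=0$, its set of components is $H^3(L;\pi_3U(N))=\Z$, and they are distinguished by the level.
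A loop in $\wt\cB(V)$ can be made constant near the ends.
By excision, it preserves orientation if a corresponding loop on a closed oriented $4$-manifold does, and this is a theorem of Donaldson \cite[\S3]{Don87}.
This proves (1).

Holonomy along a line from one end to the other is an equivariant map $\wt\cB(V)\longra U(N)$.
Its homotopy fiber is a component of the based gauge group.
Since $L$ is a rational homology sphere, this fiber is rationally a point if $N=2$ and a $K(\Q,2)$ if $N=3$.
The homotopy quotient of $U(N)$ by $\wt K(V)$ is a bundle of partial flag manifolds over $B\Aut_G(V_-)$.
So it is simply connected, and its cohomology is generated by the Chern classes of the $\bV^\psi_\pm$.
Therefore $H^*_{\wt K(V)}(\wt\cB(V))$ is concentrated in even degrees, and it is generated by these Chern classes if $N=2$.
This ring is the polynomial ring on $c_1(\bV_+)$ over $H^*_{K(V)}(\wt\cB(V))$.
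This proves (2).

For the same reason, (3) reduces to the surjectivity of
\[
H^*_{\wt K(V)}(\wt\cB(V))\longra H^*_{\wt K(E)}(\wt\cB(E))[t],
\]
where $t$ is the generator for the circle of automorphisms of $\chi$.
The framings extend the universal bundle $\bV$ over $\wh M\simeq S^4$, so there is a slant product $\mu:=\ch_3(\bV)/[\wh M]$.
The flat line contributes nothing to it.
In rank two, $\ch_3=\frac12c_1\ch_2-\frac1{12}c_1^3$.
So $\mu$ restricts to $-\frac k2c_1(\bE_+)$, and $c_1(\bV_+)+2\mu/k$ restricts to $t$.
Each Chern class of each $\bE^\psi_\pm$ is a polynomial in $t$ and the Chern classes of $\bV^\psi_\pm$.
Hence the map is onto.
\end{proof}

%------------------------------------------------------------------------------
\section{Perturbation of the instanton equation}\label{sec:perturb}

Select a smooth function $\beta:\R\longra[0,1]$ that equals $1$ on $(-\infty,0]$, equals $0$ on $[1,\infty)$, and is strictly decreasing in between.
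We normalize the position of a connection by the function
\[
c(A):=\int_Z\beta(\tau)\,|F_A|^2-\eps.
\]
For $k\geqslant1$, $R\geqslant1$ and $D>0$, call a framed connection \emph{$(k,R,D)$-confined} if
\begin{equation}\label{eqn:confined}
\begin{gathered}
\int_{Z(-\infty,-R]}|F_A|^2\leqslant\eps,\qquad
\int_{Z[-R-2,R+2]}|F_A|^4\leqslant D,\\
\frac d{8\pi^2}\int_Z\beta(\tau-R)\tr(F_A\wedge F_A)\geqslant k-\tfrac12.
\end{gathered}
\end{equation}
Write $\|\cdot\|_A$ for the $L^2_l$ norm defined by the covariant derivative of $A$.

\begin{defn}\label{defn:admissible}
A \emph{perturbation} assigns to each framed connection $A$ on a bundle $V$ of rank two or three, and to each $w\in\R^n$, an element
\[
\sigma(A,w)\in L^2_l\bigl(\Lambda^+\otimes\mathfrak u(V)\bigr)\oplus\R\oplus\R^n.
\]
We require the following.
\begin{enumerate}
\item For some $a$, it is a smooth gauge-equivariant function of $w$ and of the restriction of $A$ to $Z(-\infty,a]$.
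\item Adding a flat line to $A$ does not change it.
Its form part vanishes on every rank-one summand of the pullback of $A$ to $M$.
\item The norm $\|\sigma(A,w)\|_A$ is bounded.
For some $(k,R,D)$, its form part is supported in $Z[-R,R]$, and $\sigma(A,w)=0$ unless $A$ is $(k,R,D)$-confined.
\end{enumerate}
An \emph{admissible equation} is an equation $s(A,w)=0$, where
\[
s(A,w)=\bigl(F_A^+,\,c(A),\,p(w)\bigr)+\sigma_1(A,w)+\cdots+\sigma_q(A,w).
\]
Here the $\sigma_j$ are perturbations, and $p:\R^n\longra\R^n$ is a product of identity maps of $\R$ and power maps $z\longmapsto z^e$ of $\C$.
The case $n=q=0$ is allowed.
\end{defn}

One equation applies simultaneously to all types of ranks two and three.
The perturbations have compact derivatives.
So $s$ is a Fredholm section over $\cB^*(V)\times\R^n$ of index $i(\End V)$, and it is orientable by Lemma~\ref{lem:cohomology}(1).
By (2), the reducible solutions of positive level are exactly the sums of a rank-two solution and a flat line.

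\begin{lem}\label{lem:compact}
Let $A_j$ be $(k,R,D)$-confined connections of a fixed rank and of level $k'\leqslant d$.
Suppose the forms $F^+_{A_j}$ are supported in $Z[-R,R]$, with $\|F^+_{A_j}\|_{A_j}$ bounded.
Then $k\leqslant k'$.
Modulo gauge, a subsequence converges in the weighted norm on each $Z(-\infty,a]$ to a framed connection of level $k''$, where $k\leqslant k''\leqslant k'$.
If $k''=k'$, then it converges in the weighted norm on $Z$.
\end{lem}

\begin{proof}
Outside $Z[-R,R]$, the form $\tr(F\wedge F)$ is the energy density.
So $k\leqslant k'$, and the energy on $Z[R+1,\infty)$ is at most $8\pi^2(k'-k+\frac12)/d<8\pi^2$.
Thus no bubble forms there.
On $Z(-\infty,-R]$ the energy is small, and Lemma~\ref{lem:decay} applies.
In between, the curvature is bounded in $L^4$.
By Uhlenbeck's theorem and elliptic regularity, the connections are then locally bounded in $L^2_{l+1}$ modulo gauge.

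So a subsequence converges as stated.
The limit is confined, and it can be framed by Lemma~\ref{lem:decay}.
Its level $k''$ lies between $k$ and $k'$, and $8\pi^2(k'-k'')/d$ is the energy lost toward $+\infty$.
If none is lost, then the tails have uniformly small energy, and Lemma~\ref{lem:decay} gives convergence on $Z$.
\end{proof}

\begin{prop}\label{prop:compact}
Let $1\leqslant k\leqslant d$.
Suppose an admissible equation has no solution of any level $1,\ldots,k-1$.
If $k<d$, then its solutions of level $k$ form a compact set modulo gauge.
If $k=d$, then any sequence of such solutions without a convergent subsequence has a subsequence of anti-self-dual connections that \emph{concentrates}: its energy converges to a point mass in $Z[0,1]$, and away from that point it converges to a flat connection in the weighted norm.
\end{prop}

\begin{proof}
Consider a sequence of solutions of one type.
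Since $p$ is proper and the perturbations are bounded, we may assume that $w$ converges.
We may also assume that the set of indices $j$ with $\sigma_j\neq0$ is constant along the sequence.

Suppose this set is nonempty.
Apply Lemma~\ref{lem:compact} with the parameters $(k_j,R_j,D_j)$ for which $R_j$ is largest.
The limit has positive level, and it is a solution by Definition~\ref{defn:admissible}(1).
So its level is $k$, and the subsequence converges.

Otherwise, the connections are anti-self-dual and satisfy $c=0$.
Their energy on $Z(-\infty,0]$ is at most $\eps$, so Lemma~\ref{lem:decay} controls that end.
If no bubble forms on any compact set, then a subsequence converges on each $Z(-\infty,a]$ to a solution.
The limit is not flat, since $c=0$.
So again its level is $k$, and the subsequence converges.
If a bubble forms, then it carries energy at least $8\pi^2$.
So $k=d$ and the bubble carries all of the energy.
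It lies in $Z[0,1]$ because $c=0$.
\end{proof}

%------------------------------------------------------------------------------
\section{Computation of virtual classes}\label{sec:virtual}

Recall the virtual class of an oriented Fredholm section $s$ with compact zero set over a Hilbert manifold $\cY$.
Select a finite-dimensional space $\cR$ of sections that spans the cokernels of the linearization along the zero set.
Near the zero set,
\[
B:=\{(y,v)\in\cY\times\cR\mid s(y)=v(y)\}
\]
is an oriented finite-dimensional manifold, and the zeros of $s$ are those of $v:B\longra\cR$.
The \emph{virtual class} is the image in $H_*(\cY)$ of the Poincar\'e dual of the relative Euler class $e(\cR,v)$.
If a compact group acts, then $\cR$ can be chosen invariant, by the Peter--Weyl theorem.

\begin{prop}\label{prop:link}
Let $E$ be a type of rank two and positive level.
Let $\chi$ be a character with $m:=\langle I(E),\chi\rangle>0$, and put $V:=E\oplus\chi$.
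Consider an admissible equation.
We allow it to be supplemented by the vanishing of an equivariant section of $\Hom(\bV_-^\psi,\bV_+^\psi)$, where $\psi\neq\chi$ occurs once in each limit.
Suppose its solutions of type $V$ form a compact set, and each reducible one is the sum of $\chi$ and a connection of type $E$.
Then the virtual class of the corresponding equation of type $E$ is zero in $H_*(\cB^*(E))$.
\end{prop}

\begin{proof}
Write $K:=K(V)$.
Select a $K$-equivariant reduction $v:B\longra\cR$ of the equation over $\wt\cB(V)\times\R^n$.
The stabilizer of a solution is either trivial or conjugate to the circle $S$ of scalars on $E$.
After shrinking $B$, the points with infinite stabilizer form the submanifold $B':=K\cdot B^S$.

The points of $B^S$ lie over sums $A_0\oplus A_1$.
The equation for $A_1$ is $F^+_{A_1}=0$.
By Lemma~\ref{lem:AHS}, it has exactly one solution modulo framings, which is transverse.
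So $B'/K$, with the section $v$ of the bundle associated with $\cR^S$, is a reduction of the equation of type $E$.
Let $\nu$ be the normal space to $B'$ at a point of $B^S$, and write $\cR=\cR^S\oplus\cR'$.
As a virtual representation of $S$, the difference $\nu-\cR'$ is the index of the off-diagonal part of the linearization, minus the off-diagonal directions of $K$.
It has weight one and complex dimension $i(\Hom(\chi,E))=m$.
Hence $\nu\cong\cR'\oplus\C^m$.

Remove an invariant tubular neighborhood of $B'$ and divide by $K$.
The result is an oriented orbifold.
Its boundary $\mathbb P$ is a bundle over $B'/K$ with fiber the weighted projective space $S(\nu)/S$.
Let $\phi\in H^*(\cB^*(E))$ have the degree of the virtual class $\zeta$ of type $E$.
By Lemma~\ref{lem:cohomology}(3), the class $\phi\,h^{m-1}$ on $\mathbb P$ extends over the orbifold.
The relative Euler class of $v$ has compact support, so Stokes' theorem gives
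\[
0=\int_{\mathbb P}\phi\,h^{m-1}\,e(\cR^S,v)\,e(\cR')
=\pm\langle\phi,\zeta\rangle\int_{S(\nu)/S}h^{m-1}e(\cR').
\]
In the second equality we used that $\phi\,e(\cR^S,v)$ has top degree on the base.
On the fiber, $e(\cR')$ is dual to the projective space of $\C^m$, and $h$ is a generator there.
So the last integral is $\pm1$.
Therefore $\zeta=0$.
\end{proof}

\begin{cor}\label{cor:vanish}
Suppose $\rho_X$ is not linear, and let $0<k<d$.
Suppose an admissible equation has no solution of any level $1,\ldots,k-1$.
\begin{enumerate}
\item Its virtual class vanishes for each type of rank two and level $k$.
\item If it has no solution of rank two and level $k$, then its virtual class vanishes for each type of rank three and level $k$.
\end{enumerate}
\end{cor}

\begin{proof}
The solutions of level $k$ form a compact set, by Proposition~\ref{prop:compact}.

(1) The virtual representation $I(E)$ has dimension $2k-2\geqslant0$.
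It is nonzero, by Corollary~\ref{cor:index}(2) if $k=1$.
So some character $\chi$ has positive multiplicity in it.
The flat line in a reducible solution of type $E\oplus\chi$ occurs in both limits.
By Corollary~\ref{cor:index}(1), it is $\chi$.
Now apply Proposition~\ref{prop:link}.

(2) All of the solutions are irreducible, so the virtual class is defined.
It has odd degree by Corollary~\ref{cor:index}(3).
So it is zero by Lemma~\ref{lem:cohomology}(2).
\end{proof}

%------------------------------------------------------------------------------
\section{Removal of fractional instantons}\label{sec:remove}

We now convert the vanishing of a virtual class into the absence of solutions.

\begin{prop}\label{prop:remove}
Let $0<k<d$ and $N\in\{2,3\}$.
Suppose an admissible equation $s=0$ has no solution of any level $1,\ldots,k-1$.
Suppose its solutions of rank $N$ and level $k$ are irreducible, and their virtual classes vanish.
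Then some admissible equation has no solution of any level $1,\ldots,k-1$, and none of rank $N$ and level $k$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Start with the unperturbed equation, and induct on $k$.
First use Corollary~\ref{cor:vanish}(1) and Proposition~\ref{prop:remove} with $N=2$.
Then use Corollary~\ref{cor:vanish}(2) and Proposition~\ref{prop:remove} with $N=3$.
The resulting equation has no rank-two solution of level $k$ either, since adding a flat line would give one of rank three.
\end{proof}

The proof of Proposition~\ref{prop:remove} has two parts.
We first remove the solutions by a term that is defined only at rank $N$ and level $k$.
We then approximate that term by a perturbation.

Write $\cY$ for the disjoint union of the spaces $\cB^*(V)\times\R^n$ over the finitely many types $V$ of rank $N$ and level $k$.
Write $\cZ\subset\cY$ for the zero set of $s$.
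It is compact by Proposition~\ref{prop:compact}.

\begin{lem}\label{lem:global}
There are integers $q,e\geqslant1$ and a continuous section $\sigma$ over $\cY\times\R^q\times\C$ such that
\[
\wh s+\sigma\quad\text{has no zero, where}\quad\wh s(y,v,z):=(s(y),v,z^e).
\]
The form part of $\sigma$ is supported in a fixed compact subset of $Z$, and $\sigma$ is bounded and continuous in the norm $\|\cdot\|_A$.
The support of $\sigma$ can be taken to lie in any neighborhood of a certain compact subset of $\cY\times\R^q\times\C$.
\end{lem}

\begin{proof}
The virtual class dies in a compact set $C\supset\cZ$.
Cover $C$ by finitely many slices.
Select nonnegative smooth functions $\phi_a$ supported in the slices, whose sum is positive on a neighborhood $\cU$ of $C$.
Over the $a$-th slice, the target bundle of $s$ is trivial, with fiber $\cV_a$.
Put $\cV:=\bigoplus\cV_a$ and $\iota(y,v):=\sum\phi_a(y)v_a$.
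Then
\[
\cW:=\{(y,v)\in\cU\times\cV\mid s(y)=\iota(y,v)\}
\]
is an affine bundle over $\cU$.
The derivative of $\iota$ in $y$ is compact, since the transition gauge transformations lie in $L^2_{l+1}$.
So the projection $\pi:\cW\longra\cV$ is Fredholm.
Its zero set is $\cZ$, and its virtual class vanishes in $H_*(\cW)$.

We next move a null-homology into finite dimensions, as in \cite{ET}.
The vectors whose form parts are smooth and compactly supported are dense in $\cV$.
All subspaces below are spanned by finitely many such vectors.
Represent the virtual class by a cycle in $\pi^{-1}(\cV_1)$, where $\cV_1$ is transverse to $\pi$ along $\cZ$.
This cycle bounds in a compact set $C'\subset\cW$.
Enlarge $\cV_1$ to be transverse to $\pi$ along $C'$.
Then, near $C'$, the derivative of $\pi$ modulo any subspace containing $\cV_1$ has a uniformly bounded right inverse.
Select $\R^q\supset\cV_1$ so large that $\pi(C')$ is very close to it.
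The implicit function theorem then deforms $C'$ into $\pi^{-1}(\R^q)$, fixing the cycle.
Hence there is a compact oriented manifold $B_0$, of codimension zero in the regular part of $\pi^{-1}(\R^q)$ and containing $\cZ$ in its interior, such that the relative Euler class of $v:B_0\longra\R^q$ vanishes in $H^q(B_0,\bdry B_0;\Q)$.

The dimensions of the components of $B_0$ differ from $q$ by fixed numbers.
So we may assume that we are in the stable range.
The obstruction to deforming $v$ relative to $\bdry B_0$ to a nowhere-zero map then lies in the cohomotopy group $\pi^q(B_0,\bdry B_0)$.
By Serre's theorem \cite{Serre}, this group is rationally $H^q(B_0,\bdry B_0;\Q)$.
So the obstruction has finite order $e$.
The obstruction for the map $(v,z^e)$ on $B_0\times D^2$ is $e$ times its double suspension, which is zero.
Thus $(v,z^e)+g$ has no zero on $\pi^{-1}(\R^q)\times\C$, for a continuous $g$ supported in $B_0\times D^2$.

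Extend $g$ to a bounded continuous map on $\cY\times\R^q\times\C$, supported near $B_0\times D^2$.
Let $b$ be a cutoff function that equals one on the support of $g$ and is also supported near $B_0\times D^2$.
Put $\sigma:=(-b\,\iota(y,v),\,g)$.
At a zero of $\wh s+\sigma$, either $b=1$, or $g=0$ and hence $v=0$.
In both cases $s(y)=\iota(y,v)$ and $(v,z^e)+g=0$, which is impossible.
\end{proof}

For the approximation we use holonomy.
Write $h_\gamma$ for the holonomy of $A$ around a loop $\gamma$.
Call a loop \emph{special} if it is a product of commutators of null-homotopic loops.
A \emph{Wilson function} is the real or imaginary part of $\tr\bigl(h_\gamma(h_{\gamma'}-1)\bigr)$, where $\gamma'$ is special.
A \emph{Wilson field} is the product of a smooth self-dual form supported in a small ball with the skew-Hermitian part of $\zeta(h_{\gamma'(x)}-1)$.
Here $\zeta\in\C$, and $\gamma'(x)$ is a special loop based at $x$, obtained by moving the constituents of a fixed special loop parallel to themselves.
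Wilson fields are smooth maps into $L^2_l$ \cite[Proposition~3.1]{Kronheimer}.
A connection of rank one has trivial holonomy around special loops.
So all of these objects satisfy Definition~\ref{defn:admissible}(1,2).

\begin{lem}\label{lem:Wilson}
Let $A$ be irreducible.
\begin{enumerate}
\item Any $L^2_l$ section of $\Lambda^+\otimes\mathfrak u(V)$ supported in $Z[-R+1,R-1]$ is an $L^2_l$ limit of values at $A$ of finite sums of Wilson fields supported in $Z[-R,R]$.
\item Wilson functions distinguish $A$ from every nonisomorphic connection of the same rank.
\end{enumerate}
\end{lem}

\begin{proof}
The holonomies of null-homotopic loops form a connected irreducible group, so its commutator subgroup is also irreducible.
Hence the elements $h_{\gamma'}-1$ span a nonzero ideal in the full matrix algebra, which is therefore the whole algebra.
This gives (1), by a partition of unity on $Z$.

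Let $A'$ be nonisomorphic to $A$ and of the same rank.
The holonomy representation of $A$ is not a summand of that of $A'$.
By the density theorem, some linear combination of loops acts as the identity for $A$ and as zero for $A'$.
Multiply it by a combination of the elements $\gamma'-1$ that acts as the identity for $A$.
Taking traces gives (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:remove}]
Take $\wh s$ and $\sigma$ from Lemma~\ref{lem:global}, and write $\wh w:=(w,v,z)$.
Note that $\wh s=0$ is admissible and has the same solutions as $s=0$.
We may assume that the support of $\sigma$ stays away from the reducible connections, and we extend $\sigma$ by zero over them.
Then $\wh s+\sigma$ still has no zero.

Select $R$ and $D$ so large, and the support of $\sigma$ so small, that the following hold.
The form parts of $\sigma$ and of all perturbations in $s$ are supported in $Z[-R+1,R-1]$.
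The inequalities \eqref{eqn:confined} hold with a definite margin on $\cZ$ and on the support of $\sigma$.
Then there is a smooth function $b$ of the three integrals in \eqref{eqn:confined} that equals one on these two sets and vanishes on all connections that are not $(k,R,D)$-confined.

Let $D_1$ bound $\|\sigma\|_A$.
Suppose that $\sigma'$ has norm at most $D_1+2$ and that its form part is supported in $Z[-R,R]$.
There is a constant $D_2$, independent of $\sigma'$, such that every solution of $\wh s+b\sigma'=0$ satisfies
\begin{equation}\label{eqn:bounds}
\operatorname{supp}F_A^+\subset Z[-R,R],\qquad\|F_A^+\|_A\leqslant D_2,\qquad|\wh w|\leqslant D_2.
\end{equation}
Let $\cK$ be the set of gauge classes of pairs $(A,\wh w)$ satisfying \eqref{eqn:bounds}, where $A$ is $(k,R,D)$-confined of rank $N$ and level $k$.
By Lemma~\ref{lem:compact}, $\cK$ is compact.
So, in the norm of the target of $\wh s$, the section $\wh s+\sigma$ is bounded below on $\cK$.

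We claim that $\sigma$ can be approximated uniformly on $\cK$, in the norm $\|\cdot\|_A$, by a finite sum $\sigma''$ of Wilson fields supported in $Z[-R,R]$ and constant vectors, whose coefficients are smooth functions of $\wh w$ and finitely many Wilson functions.
Near each point of $\cK\cap\operatorname{supp}\sigma$, this holds with constant coefficients, by Lemma~\ref{lem:Wilson}(1) and continuity.
By Lemma~\ref{lem:Wilson}(2) and the compactness of $\cK$, each such point has bump functions of the required kind with arbitrarily small support in $\cK$.
Off the support of $\sigma$, we use the approximation zero.
A partition of unity proves the claim.

Multiply $\sigma''$ by a cutoff function of $\|\sigma''\|_A^2$ to obtain $\sigma'$, which equals $\sigma''$ on $\cK$ and has norm at most $D_1+2$ everywhere.
The formula for $b\sigma'$ makes sense for all types, and it is a perturbation.
Since $b\sigma=\sigma$, the admissible equation $\wh s+b\sigma'=0$ has no solution in $\cK$ if the approximation is close enough.

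Finally, consider a solution of this equation, either of level $1,\ldots,k-1$ or of rank $N$ and level $k$.
If $b=0$ there, then it solves $s=0$.
So it lies in $\cZ$, where $b=1$, a contradiction.
If $b\neq0$, then it is confined and satisfies \eqref{eqn:bounds}.
By Lemma~\ref{lem:compact}, its level is at least $k$.
So it lies in $\cK$, again a contradiction.
\end{proof}

%------------------------------------------------------------------------------
\section{Application to concentrated instantons}\label{sec:collar}

Fix a nontrivial character $\psi$ of $G$.
Write $\theta:=1\oplus\psi$, and consider the type $E:=(\theta,\theta,d)$.
By Proposition~\ref{prop:index},
\begin{equation}\label{eqn:m}
I(E)=2\,\C G-1-\psi,\qquad\text{so}\qquad\langle I(E),1\rangle=1.
\end{equation}
Put $u:=c_1\Hom(\bE_-^1,\bE_-^\psi)\in H^2(\cB^*(E))$, and let $\Omega:=\tau^{-1}(-1,2)$.

One can graft the standard instanton into the flat connection $\theta$, with center $x\in\Omega$ and small scale $\lambda$.
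The gluing parameter lies in a copy of $SO(3)$, taken modulo the circle $\Aut_G(\theta)/U(1)$.
So these data form an $S^2$-bundle over $\Omega\times(0,\lambda_0)$, and $u$ has degree $\pm2$ on its fiber.

\begin{prop}\label{prop:collar}
For small $\lambda_0$, this $S^2$-bundle parametrizes an open set of regular anti-self-dual connections in $\cB^*(E)$.
This set contains all but finitely many terms of each concentrating sequence.
As $\lambda\to0$, the holonomy of each such connection along any fixed periodic line differs by $o(1)$ from that of the grafted connection, uniformly in the other parameters.
\end{prop}

For closed manifolds, this is the standard description of the end of the moduli space \cite{Don87}, \cite[\S8.2]{DK}.
Taubes treated periodic ends under other hypotheses \cite{Taubes}.
So we include the argument.

\begin{proof}
Change the metric conformally, so that the annulus from radius $\lambda$ to a fixed small radius around $x$ becomes a neck, approximately $S^3\times[0,T]$, with $T=\log(1/\lambda)+O(1)$.
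Use the weight that equals $1$ on the instanton, $e^{\delta t}$ on the neck, and $e^{\delta T+\delta|\tau|}$ beyond it.
The weight is at least one, so multiplication is bounded uniformly in $T$.
The standard instanton decays like $e^{-2t}$ on the neck.
Cut it off near $t=T$.
The grafted connection $A_0$ then has $F^+_{A_0}$ of weighted norm $O(e^{(\delta-2)T})$.

The linearized operator of $A_0$ is obtained by gluing two Fredholm operators.
The first is that of the framed instanton on $\R^4$.
It is onto, and its kernel consists of the variations of center, scale and gluing parameter.
The second is that of $\theta$ on $Z-\{x\}$, with slow growth allowed at the puncture.
It has the same kernel and cokernel as on $Z$.
By Lemma~\ref{lem:AHS}, it is onto, and its kernel consists of the variations of the framing at $+\infty$.
By linear gluing \cite[\S3.3]{Don02}, the operator of $A_0$ has a uniformly bounded right inverse, and its kernel is close to the span of all these variations.
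The contraction principle gives a regular solution that is $o(1)$-close to $A_0$.
It also shows that, modulo gauge, each solution within a fixed small distance of $A_0$ is obtained from exactly one nearby value of the parameters and the framing.
Parameters giving isomorphic solutions are necessarily close, modulo changes of framing.
So the parametrization is an open embedding.

Conversely, after rescaling, a concentrating sequence converges on compact sets to the standard instanton, which carries all of the energy.
The proof of Lemma~\ref{lem:decay} applies to the neck together with everything beyond it, since $S^3$ and $M$ minus finitely many balls are simply connected.
It gives decay at a fixed exponential rate, and we may assume that $\delta$ is smaller than this rate.
So the terms of the sequence are $o(1)$-close to grafted connections in the weighted norm.
Finally, the weight grows exponentially along a periodic line in both directions away from the instanton.
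So the weighted norm controls holonomy along such a line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Suppose that an admissible equation $s=0$ has no fractional solution.
Select three disjoint parallel periodic lines $\gamma_1,\gamma_2,\gamma_3$ in $Z$, running from $-\infty$ to $+\infty$.
A framed connection has holonomies $h_1,h_2,h_3:V_-\longra V_+$ along them.
For the types $E$ and $V:=E\oplus1$, let $\Phi$ be the component of $h_1+h_2+h_3$ from the $\psi$-line of $V_-$ to the $\psi$-line of $V_+$.

First, we show that the equation $(s,\Phi)=0$ of type $E$ has zero virtual class.
Along a concentrating sequence, at least two of the three holonomies converge to the common holonomy $h_0$ of the flat limit.
So $|\Phi|\geqslant1-o(1)$.
By Proposition~\ref{prop:compact}, the solutions of $(s,\Phi)=0$ of types $E$ and $V$ therefore form compact sets.
The flat line in a reducible solution of type $V$ is $1$ or $\psi$.
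If it were $\psi$, then $|\Phi|=3$.
So Proposition~\ref{prop:link} applies with $\chi=1$, by Equation~\eqref{eqn:m}.
Hence the virtual class $\cC\in H_4(\cB^*(E))$ is zero.

Second, we compute a nonzero number from $\cC$.
Near the concentrated instantons, all perturbations vanish, since the second inequality in \eqref{eqn:confined} fails.
There, the equation is $(F^+,c,p)=0$.
Cut off the end in Proposition~\ref{prop:collar} at a small scale $\lambda$, and move $(c,p)$ to a nearby regular value.
We obtain a compact virtual $6$-manifold $\cN$.
Its boundary consists of $\deg(p)>0$ coherently oriented copies of a level set of $c$ in the $S^2$-bundle over $\Omega\times\{\lambda\}$.
On this bundle, $c$ is uniformly close to $8\pi^2\beta(\tau(x))-\eps$.
So the level set is dual to the pullback of a generator of $H^1_c(Z;\Z)$.

Consider the complex $2$-plane bundle over $\cB^*(E)$
\[
\bF:=\Hom(\bE_-,\bE_+^\psi)=\bF_1\oplus\bF_\psi,\qquad\text{where }\bF_\chi:=\Hom(\bE_-^\chi,\bE_+^\psi).
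\]
The section $(0,\Phi)$ has no zero on $\bdry\cN$.
Its relative Euler class satisfies
\[
\langle c_1(\bF_1)\,u,\;\cC\rangle=\bigl\langle e(\bF,(0,\Phi))\,u,\;[\cN,\bdry\cN]\bigr\rangle.
\]
The $\psi$-row of the unitary matrix $h_1$ is a section of $\bF$ with no zero anywhere.
So the relative Euler class is, up to sign, the coboundary of the difference class $\alpha\in H^3(\bdry\cN)$ of these two sections.

On $\bdry\cN$, the section $(0,\Phi)$ is linearly homotopic, through sections without zeros, to the $\psi$-row of $h_0$.
So $\alpha$ is determined by $h_0^{-1}h_1$, which we may compute on the grafted connections.
It is close to the identity when the center $x$ is far from $\gamma_1$ compared with $\lambda$.
Let $x$ cross a normal $3$-disc to $\gamma_1$, with normal coordinate $\lambda b$ for $b\in\operatorname{Im}\mathbb H$.
Up to conjugation and the sign of $b$, the element $h_0^{-1}h_1$ is close to the holonomy of the standard instanton along a straight line, which is \cite{AM}
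\[
-\exp\bigl(\pi b\big/\sqrt{1+|b|^2}\bigr)\in SU(2).
\]
This map from $\operatorname{Im}\mathbb H\cup\{\infty\}$ to $SU(2)$ has degree $\pm1$.
Hence $\alpha$ is dual to the preimage of $\pm\gamma_1$.
The line $\gamma_1$ meets the level set algebraically once, and $u$ has degree $\pm2$ on the fiber $S^2$.
Therefore
\[
\langle c_1(\bF_1)\,u,\;\cC\rangle=\pm\langle\alpha\,u,[\bdry\cN]\rangle=\pm2\deg(p)\neq0.
\]
This contradicts $\cC=0$.
\end{proof}

%------------------------------------------------------------------------------
\section{Classification of $h$-cobordism and homeomorphism types}\label{sec:classify}

It remains to apply topological surgery, which is available since $\Z\times G$ is a good group \cite{FQ}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{thm:remove} and~\ref{thm:exist}, $\rho_X$ is linear.

Consider the structure set $\mathcal S^h_{\mathrm{TOP}}(S^1\times L)$.
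A homotopy equivalence has zero signature obstruction, so its normal invariant lies in a finite set, parametrized by $H^2(S^1\times L;\Z/2)$.
The structures with a given normal invariant form an orbit of the group \cite{Ranicki}
\[
L_5^h(\Z[\Z\times G])=L_5^h(\Z G)\oplus L_4^p(\Z G).
\]
The first summand is finite.
The second is finitely generated, and the multisignature on it has finite kernel \cite[\S13A]{Wall}.
The multisignature of the second component of a surgery obstruction is the $G$-signature of a transverse hypersurface in the normal cobordism.
So, up to sign, it is the change in $\rho$.
Up to finite index, the elements whose multisignature is a multiple of the regular representation come from $L_4(\Z)$, and these act trivially.
Hence $\rho$ is finite-to-one on the structure set.
Since there are finitely many linear functions, this gives the finiteness assertion.

Now suppose $d$ is odd, and orient $L':=L(\xi,\eta)$ so that $\rho_X=\rho_{S^1\times L'}$.
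For odd $d$, the $\rho$-invariant modulo virtual characters determines the class of $Y$ in $H_3(G;\Z)$, and hence the first $k$-invariant of $Z$; see \cite[\S14E]{Wall}.
So there is a homotopy equivalence $X\longra S^1\times L'$ that respects the orientations and the identifications with $G$.
By \cite[Lemma~3.5, Corollary~3.6]{Khan}, the group $\mathcal S^h_{\mathrm{TOP}}(S^1\times L')$ is the reduced group $\wt L_4^p(\Z G)$, which is free abelian and detected by the multisignature.
So our structure is trivial.
That is, $X$ is $h$-cobordant to $S^1\times L'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use two results of Khan.
By \cite[Theorem~1.6]{Khan}, apart from the rotation of $S^1$, the conjugacy classes of free $C_\ell$-actions correspond to the homeomorphism types of closed manifolds homotopy equivalent to some $S^1\times L$, where $L$ has order $d$ and $1<d\,|\,\ell$.
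By \cite[Proposition~3.2, Corollary~5.3]{Khan}, the homeomorphism types in one $h$-cobordism class are the image of a quotient of $\wt K_0(\Z C_d)$.

The orbit space of a smoothable action is smoothable.
By Theorem~\ref{thm:main}, it is $h$-cobordant to one of at most $\varphi(d)$ products $S^1\times L'$.
This gives the bound.
If $\ell\leqslant19$ is prime, then $\wt K_0(\Z C_\ell)$ is the ideal class group of the $\ell$-th cyclotomic field, which is zero.
So the orbit space is homeomorphic to $S^1\times L'$, and the action is conjugate to the corresponding linear action on $S^3$.
Conversely, the listed actions are smooth.
\end{proof}

%------------------------------------------------------------------------------
\end{document}
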